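# Fractional Coloring of Degenerate Graphs with an Arbitrary Forbidden Subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Triangle-free $d$-degenerate graphs have fractional chromatic number $O(d/\log d)$, but this bound can fail when a different graph is excluded. We determine the correct order for *every* forbidden graph $H$ containing a cycle. The largest fractional chromatic number of an $H$-free $d$-degenerate graph has order $d/L_h(d)$, where $L_h$ is the $h$-fold iterated logarithm and $h$ is an explicit invariant, the *depth* of $H$. The depth equals $\chi(H)-2$ or $\chi(H)-1$, according to a recursion on the blocks of $H$. In particular, the bound $O(d/\log d)$ holds exactly when each block of $H$ splits into an independent set and a forest. For a large class of graphs we locate the leading constant between 1 and 4. We also show that no absolute constant works for all $H$.

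## 1 Introduction

The constructions of Zykov (1949) and Descartes (1954) show that excluding triangles does not improve the greedy bound $d+1$ on the chromatic number of a $d$-degenerate graph. Under a bound $\Delta$ on the maximum degree the situation is different. Johansson (1996) colored triangle-free graphs with $O(\Delta/\log\Delta)$ colors. Alon, Krivelevich and Sudakov (1999) conjectured the same bound for every fixed forbidden subgraph, and a proof appears in a recent preprint (OpenAI, 2026).

Harris (2019) conjectured that the logarithmic saving for triangle-free graphs survives under degeneracy if the chromatic number is replaced by the fractional chromatic number $\chi_f$. Martinsson (2025) proved this; see also Martinsson and Steiner (2025). Bradač, Fox, Steiner, Sudakov and Zhang (2026) then showed that the statement fails for larger cliques, and asked for the correct bound (their Problem 4.1). In this paper we study the question in the generality of the Alon–Krivelevich–Sudakov conjecture. We seek the order of

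$$f(d,H)=\sup\{\chi_f(G): G\text{ is } d\text{-degenerate and has no subgraph isomorphic to }H\}$$

for every fixed graph $H$.

We find that $f(d,H)$ has order $d/L_h(d)$, where $h$ is the depth of $H$. In contrast with the maximum degree setting, the answer depends on $H$, and the chromatic number of $H$ does not determine it. For instance, $K_{1,2,2}$ and $K_{2,2,2}$ are both 3-chromatic, but the first gives $d/\log d$ and the second gives $d/\log\log d$.

Our upper bound constructs a random independent set in $h$ rounds. In each round, every vertex receives a random independent subset of its neighborhood. We eliminate the edges from the vertex to a quantile of this random set, that is, to the neighbors which it covers with sufficient probability. The main difficulty for general $H$ is to produce suitable random sets. Excluding $H$ constrains the common neighborhoods of several vertices, and may say nothing useful about the neighborhood of one. We address this with a decomposition that works with densities and passes through the cut vertices of $H$ at every level of the recursion.

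Several earlier results are close to ours. On the side of upper bounds:

- Dhawan (2026) obtained $O(d/\log d)$ when neighborhoods have bounded chromatic number.
- Dhawan, Nguyen and Rathi (2026) treated sparse neighborhoods.
- Kuang, Lin and Wang (2026) found the leading constant for complete bipartite $H$, and lowered the constant for triangles from 4 to below 3.

Our sampling step is a version of Dhawan's procedure and entropy estimate, which build on Martinsson's process. We add a bound on clique probabilities that allows the step to be iterated. Our lower bound combines the iterated Zykov construction of Bradač et al. (2026) with the removal of short cycles in the manner of Erdős (1959). Its first level recovers the high-girth examples of Allen, Dhawan and Noel (2026). To our knowledge, no bound of the form $o(d)$ has been published even for $K_{2,2,2}$.

Section 2 defines depth and states the main theorem. Section 3 gives the lower bound and Section 4 the upper bound. Section 5 evaluates the answer for familiar graphs. Section 6 treats families and leading constants, and Section 7 concludes. The proofs are in the appendix.

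## 2 Degeneracy, Coverage and Depth

All graphs are finite and simple, and subgraphs need not be induced. Logarithms are natural. We put $L_0(d)=d$, $L_{j+1}(d)=\log L_j(d)$ and $\log^+x=\max\{0,\log x\}$. We write $E_t\vee F$ for the graph obtained from $F$ by adding $t$ new vertices, each joined to all of $F$.

We maintain the following assumption for the upper bounds.

**Assumption 1.**
(i) $H$ is a fixed graph containing a cycle.
(ii) $G=(V,E)$ is $H$-free.
(iii) $V$ is linearly ordered, and each vertex $v$ has a set $N^-(v)$ of at most $d$ earlier neighbors.

The set of later neighbors of $v$ is $N^+(v)$. Asymptotic notation refers to $d\to\infty$ and is uniform over $G$ and its vertices.

The *coverage function* of a random set $J\subseteq V$ is $v\mapsto\mathbb P(v\in J)$. Following Molchanov (2005), its *$\tau$-quantile* is

$$Q_\tau(J)=\{v:\mathbb P(v\in J)\ge\tau\}.$$

By definition, $1/\chi_f(G)$ is the largest $\tau$ for which some random independent set has $Q_\tau=V$. By linear programming duality,

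$$\frac1{\chi_f(G)}=\min_\mu\ \max_{I\text{ independent}}\mu(I),\tag{2.1}$$

where $\mu$ ranges over probability measures on $V$.

**Definition 1 (Depth).** A forest has depth $0$. If $H$ contains a cycle, its depth is

$$h(H)=1+\max_B\ \min_I\ h(B-I),$$

where $B$ ranges over the 2-connected blocks of $H$ and $I$ over the nonempty independent sets of $B$. We call $H$ *flat* if deleting some $h(H)$ independent sets from it leaves a forest.

Two examples will accompany the discussion.

**Illustrative Design 1.** Let $H=K_{2,2,2}$, the octahedron. Deleting any independent set leaves a cycle, while deleting two color classes leaves a forest. Thus $H$ is flat and has depth 2.

**Illustrative Design 2.** Take three disjoint copies of the wheel $K_{1,2,2}$ and join their hubs in a triangle. Every block becomes a forest after the deletion of an independent set, so the depth is 1. However, deleting an independent set that contains a hub leaves the rim of that wheel, and deleting one that contains no hub leaves the triangle. This graph is not flat, which explains why Definition 1 treats blocks separately.

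**Proposition 2.1.** *Depth does not increase on passing to a subgraph. If deleting $m$ independent sets from $H$ leaves a forest, then $h(H)\le m$. If $H$ has an edge, then $\chi(H)-2\le h(H)\le\chi(H)-1$.*

Our main result is the following.

**Theorem 2.2.** *Let $H$ contain a cycle and let $h=h(H)$. There is a constant $C_H$ such that, as $d\to\infty$,*

$$(1-o(1))\frac{d}{L_h(d)}\ \le\ f(d,H)\ \le\ C_H\frac{d}{L_h(d)}.$$

*If $H$ is flat and $h\ge2$, then $C_H$ can be replaced by $4+o(1)$.*

The remaining case is elementary. If $H$ is a forest, then $H$-free graphs have bounded degeneracy, so $f(d,H)$ is bounded.

## 3 The Classic Construction and Its Extension

### 3.1 Review

Zykov's construction repeatedly attaches a new vertex to a tuple of old ones. Bradač et al. (2026) attach a whole copy of a graph $\Gamma$ in its place. An independent set can enter the copy only if it misses the tuple, so it must concentrate on a small share of the copies. This replaces the saving over the greedy bound by its logarithm. For $K_r$-free graphs, iteration gives a lower bound of order $d/L_{r-2}(d)$.

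### 3.2 Analysis of the small subgraphs

To exclude a general $H$, we need to control all small subgraphs of the construction. We do this by using only a sparse random selection of the tuples.

**Proposition 3.1.** *Let $\Gamma$ be $d'$-degenerate, put $\alpha=1/\chi_f(\Gamma)$, and let $k,T,g$ be positive integers. There is a $(d'+k)$-degenerate graph $G'$, with vertices divided into layers $1,\dots,T$, such that:*

*(i)* $\displaystyle \frac1{\chi_f(G')}\le\frac{2+\log^+(\alpha k)}{k}+\frac\alpha T$;

*(ii) every 2-connected subgraph $B$ with at most $g$ vertices has an independent set $I$, possibly empty, such that $B-I$ lies in a copy of $\Gamma$ in one layer and $I$ lies in lower layers.*

Starting from a single vertex, the first application gives a graph without short cycles. Each further application raises the depth of small subgraphs by at most one.

**Theorem 3.2.** *For fixed $h,g\ge1$ there are $d$-degenerate graphs with fractional chromatic number at least $(1-o(1))d/L_h(d)$ in which every subgraph with at most $g$ vertices has depth at most $h-1$.*

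Taking $h=h(H)$ and $g=|V(H)|$ gives the lower bound in Theorem 2.2. In Illustrative Design 1, two applications still avoid the octahedron, and the resulting lower bound has order $d/\log\log d$.

## 4 Sampling with Quantiles of Random Sets

### 4.1 One round of sampling

We first describe a procedure that eliminates a prescribed collection of edges without increasing the relative frequency of any clique.

**Proposition 4.1.** *Let $\Gamma$ be an ordered graph in which each vertex $y$ has $d_y$ earlier neighbors. For each vertex $a$, let $J_a$ be a random independent subset of its later neighbors. Fix $\tau\in(0,1]$, $\lambda\ge1$ and $0<q<1/(1+\lambda)$, and put*

$$\kappa=(1+\lambda)\log\frac{1+\lambda}{\lambda\tau},\qquad \Lambda=\log\frac1{(1+\lambda)q}.$$

*There is a random vertex set $Z$ such that:*

*(i) $Z$ contains no edge $ay$ with $y\in Q_\tau(J_a)$;*

*(ii) $\mathbb P(K\subseteq Z)\le q^{|K|}$ for every clique $K$;*

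*(iii) $\mathbb P(y\in Z)\ge q\,(1-\kappa qd_y/\Lambda)$ for every vertex $y$.*

Nonadjacent vertices can be strongly correlated in $Z$. For this reason we never count copies of $H$ inside a sampled set. All information about $H$ is extracted from $G$ before sampling begins.

### 4.2 Construction of the random sets

For a tuple $\sigma\in V^j$, let $N^+(\sigma)$ be the set of common later neighbors of its entries. For the empty tuple this set is $V$.

**Definition 2 (Cell system).** A *cell system* $\mathcal C$ of order $j$ assigns to each $\sigma\in V^j$ a family of disjoint subsets of $N^+(\sigma)$, called the *cells of $\sigma$*. For nonempty $U\subseteq V$, put

$$R(U)=\{\sigma: U\text{ lies in one cell of }\sigma\},\qquad \delta_{\mathcal C}(U)=|R(U)|/d^j.$$

For a graph $F$, let $\delta_{\mathcal C}[F]$ be the maximum of $\delta_{\mathcal C}(U)$ over the vertex sets $U$ of copies of $F$ in $G$, or $0$ if there is no copy. A *$C$-refinement* of $\mathcal C$ partitions each cell into at most $C$ cells.

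Since $R(U)\subseteq N^-(u)^j$ for $u\in U$, all these densities are at most 1. If $F$ is a subgraph of $F'$, then $\delta_{\mathcal C}[F']\le\delta_{\mathcal C}[F]$.

Two operations on cell systems correspond to the two steps in Definition 1. The first passes from a graph to its blocks.

**Lemma 4.2.** *For every connected graph $F$ with at least two vertices there are $c,C>0$ with the following property. Suppose that $\delta_{\mathcal C}[F]\le\varepsilon$, where $0<\varepsilon\le1$, and that a graph $B$ contains a copy of each block of $F$, bridges included. Then some $C$-refinement $\mathcal C'$ satisfies $\delta_{\mathcal C'}[B]\le C\varepsilon^c$.*

The second removes an independent set. Given $\mathcal C$ of order $j$, define $\mathcal C^+$ of order $j+1$ as follows. If $a$ lies in a cell $X$ of $\sigma$, then $(\sigma,a)$ has the single cell $X\cap N^+(a)$. Otherwise it has no cell.

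**Lemma 4.3.** *If $\delta_{\mathcal C}[E_t\vee F]\le\varepsilon$, then $\delta_{\mathcal C^+}[F]\le\varepsilon^{1/t}+t/d$.*

Alternating these operations reduces $H$ to a single edge.

**Proposition 4.4.** *Under Assumption 1, let $h=h(H)$. There are constants $C,\gamma>0$, with $\gamma\le1$ and depending only on $H$, such that for large $d$ there are cell systems $\mathcal C_0,\dots,\mathcal C_h$ of orders $0,\dots,h$ satisfying:*

*(i) $\mathcal C_0$ partitions $V$ into at most $C$ cells;*

*(ii) $\mathcal C_{j+1}$ is a $C$-refinement of $\mathcal C_j^+$ for each $j<h$;*

*(iii) $\delta_{\mathcal C_h}[K_2]\le d^{-\gamma}$.*

*If $H$ is flat, we can also require that every tuple has at most one cell in each $\mathcal C_j$ with $j<h$.*

### 4.3 The upper bound

We now pass through these systems in reverse order. Suppose that every surviving edge has small density in $\mathcal C_{j+1}$. Then a random cell of a random tuple ending in $a$ typically contains few surviving edges, and pruning it gives an independent set $J_a$. A low quantile of $J_a$ contains the later neighbors $y$ for which $ay$ has large density in $\mathcal C_j$. Proposition 4.1 eliminates these edges at the cost of one logarithm.

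**Theorem 4.5.** *Under Assumption 1, $\chi_f(G)=O(d/L_h(d))$, where $h=h(H)$. If $H$ is flat and $h\ge2$, then $\chi_f(G)\le(4+o(1))d/L_h(d)$.*

In Illustrative Design 1, the first round eliminates the edges whose ends have many common earlier neighbors, and the second produces an independent set. In Illustrative Design 2, the refinements deal with the cut vertices, and one round suffices. Theorems 3.2 and 4.5 together prove Theorem 2.2.

## 5 Applications

The case of depth one identifies the forbidden graphs for which the bound conjectured by Harris holds.

**Corollary 5.1.** *Let $H$ contain a cycle. Then $f(d,H)=O(d/\log d)$ if and only if every block of $H$ has an independent set whose deletion leaves a forest. Otherwise $f(d,H)\ge(1-o(1))d/\log\log d$.*

Proposition 2.1 also gives the following values.

| Forbidden graph $H$ | Order of $f(d,H)$ |
|---|---|
| Bipartite, containing a cycle | $d/\log d$ |
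| Complete $r$-partite, all parts of size at least 2 | $d/L_{r-1}(d)$ |
| Complete $r$-partite, $r\ge3$, some part of size 1 | $d/L_{r-2}(d)$ |
| $\chi(H)=r\ge3$, and deleting some edge lowers $\chi$ | $d/L_{r-2}(d)$ |

In the second row, deleting an independent set leaves $r-1$ parts intact, so the depth is $r-1$ by induction. In the last two rows, deleting $r-2$ suitable color classes leaves, respectively, a star or a graph with one edge.

All graphs in the table are flat. Their leading constants therefore lie between 1 and 4 whenever the depth is at least two. The third row includes the case $H=K_r$ raised by Bradač et al. (2026).

## 6 Extensions

### 6.1 Families of forbidden graphs

Excluding finitely many graphs changes the answer by at most a constant factor, compared with excluding one of smallest depth.

**Corollary 6.1.** *Let $\mathcal H$ be a finite nonempty family of graphs, each containing a cycle, and let $h$ be their minimum depth. The supremum of $\chi_f$ over $d$-degenerate graphs containing no member of $\mathcal H$ is $\Theta(d/L_h(d))$.*

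Indeed, Theorem 4.5 applies to a member of depth $h$. The graphs of Theorem 3.2 avoid all members once $g$ is large enough.

### 6.2 Dependence of the constant on $H$

Gluing blocks at cut vertices does not increase the depth, and so does not increase the order of $f(d,H)$. It can, however, make the leading constant arbitrarily large.

**Theorem 6.2.** *For every positive integer $T$ there is a graph $H_T$ of depth one with $f(d,H_T)\ge(T-o(1))d/\log d$.*

## 7 Conclusions

We have determined the order of the largest fractional chromatic number of $d$-degenerate graphs excluding any fixed graph or finite family. It is governed by depth, which counts the rounds of splitting into blocks and deleting independent sets that are needed to reach a forest. We have not determined the exact leading constants. For flat graphs of depth at least two, a factor of four separates our bounds.

## A Appendix

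### A.1 Proofs in Sections 2 and 3

**Proof of Proposition 2.1.** We prove monotonicity by induction on $|V(H)|$. A 2-connected block $B'$ of a subgraph of $H$ lies in a 2-connected block $B$ of $H$. Let $I$ attain the minimum for $B$. Put $I'=I\cap V(B')$, or let $I'$ be a single vertex of $B'$ if this intersection is empty. Then $B'-I'$ is a subgraph of $B-I$, so $h(B'-I')\le h(B-I)$ by induction.

For the second claim, use induction on $m$; the case $m=0$ is the definition. In each 2-connected block, delete its intersection with the first independent set, or a single vertex if that intersection is empty. The remaining graph becomes a forest after deleting $m-1$ independent sets.

Deleting all color classes but one now gives $h(H)\le\chi(H)-1$. Finally, $\chi(H)\le h(H)+2$ follows by induction. Forests are 2-colorable, the chromatic number is the maximum over blocks, and $\chi(B)\le\chi(B-I)+1$. ∎

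**Proof of Proposition 3.1.** Let $n=|V(\Gamma)|$. By (2.1), choose a probability measure $\mu$ on $\Gamma$ giving every independent set mass at most $\alpha$. Put $b=8nk^2$ and let $m$ be a large integer.

Layer $i$ consists of $m_i=mb^i$ disjoint copies of $\Gamma$. Let $w_i$ be the average of $\mu$ over these copies, and put $\bar w_i=(w_1+\dots+w_i)/i$. Each copy in a layer $i\ge2$ draws $k$ *anchors* from $\bar w_{i-1}$, all draws being independent. Join every vertex of the copy to its anchors. Ordering by layers, and within each copy by a degeneracy order, shows that the graph is $(d'+k)$-degenerate.

*Independent sets.* By Hoeffding (1963), an average of $N$ independent $[0,1]$-valued variables exceeds its mean by $\epsilon$ with probability at most $e^{-2N\epsilon^2}$. Fix a set $A$ of vertices below layer $i$. With probability at least $1-e^{-m_i/(2k^2)}$, the fraction of copies in layer $i$ having no anchor in $A$ is at most

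$$e^{-k\bar w_{i-1}(A)}+\frac1{2k}.\tag{A.1}$$

There are at most $2nm_i/b=m_i/(4k^2)$ vertices below layer $i$. By a union bound, (A.1) holds for all $i$ and $A$ with probability tending to one as $m\to\infty$.

On this event, let $I$ be independent and put $\beta=(1+\log^+(\alpha k))/k$. We always have $w_i(I)\le\alpha$. A copy with an anchor in $I$ is disjoint from $I$. Hence $\bar w_{i-1}(I)\ge\beta$ implies

$$w_i(I)\le\alpha e^{-k\beta}+\frac{\alpha}{2k}\le\frac1{ek}+\frac1{2k}\le\beta.$$

Induction on $i$, according to whether $\bar w_{i-1}(I)\ge\beta$ or not, gives $\sum_{l\le i}w_l(I)\le\beta i+\alpha$. Thus

$$\bar w_T(I)\le\beta+\alpha/T.\tag{A.2}$$

*Short cycles.* Form a multigraph $\mathcal Q$ whose nodes are the $M=\sum_im_i$ copies. For each draw, add an edge from the drawing copy to the copy containing the anchor. A draw lands in any given copy with probability at most $1/m$. The expected number of cycles of lengths $2,\dots,g$ is therefore at most $\sum_{l=2}^g(Mk/m)^l$, which does not depend on $m$.

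For large $m$, fix an outcome satisfying (A.1) with at most $\sqrt m$ such cycles. Delete one copy from each cycle to obtain $G'$. This removes $\bar w_T$-mass at most $m^{-1/2}$. By (2.1) and (A.2),

$$1/\chi_f(G')\le(\beta+\alpha/T)/(1-m^{-1/2}),$$

which gives (i) for large $m$.

*Small subgraphs.* Let $B$ be a 2-connected subgraph of $G'$ with at most $g$ vertices. The copies meeting $B$ induce a tree in $\mathcal Q$. Let $X$ be one of these copies in the highest layer.

Each component of the tree minus $X$ is attached to $X$ by one edge, which corresponds to an anchor $s$ of $X$. Every edge of $B$ leaving the copies in this component contains $s$. Since $B$ has no cut vertex, $s$ is the only vertex of $B$ in these copies. Vertices in different components are nonadjacent. Thus $I=V(B)\setminus X$ satisfies (ii). ∎

**Proof of Theorem 3.2.** Fix $\eta\in(0,1)$ and put $k'=\lfloor\eta d/h\rfloor$ and $k''=\lfloor(1-\eta)d\rfloor$. Let $G_0=K_1$. Obtain $G_i$ from $G_{i-1}$ by Proposition 3.1, using $k=T=k'$ for $i<h$ and $k=T=k''$ for $i=h$. Then $G_h$ is $d$-degenerate.

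A graph consisting of an independent set and one further vertex has no cycle. Hence (ii) shows that subgraphs of $G_1$ with at most $g$ vertices are forests. By (ii) and induction, such subgraphs of $G_i$ have depth at most $i-1$. If the set $I$ in (ii) is empty, we delete any one vertex instead.

The numbers $c_i=k'/\chi_f(G_i)$ satisfy $c_0=k'$ and $c_i\le3+\log^+c_{i-1}$ for $1\le i<h$. Consequently $c_{h-1}=O(L_{h-1}(d))$, and

$$\chi_f(G_h)\ge\frac{k''}{3+\log^+(c_{h-1}k''/k')}\ge\frac{k''}{L_h(d)+O(1)}.$$

Since $\eta$ is arbitrary, the theorem follows. ∎

### A.2 Proofs in Section 4

**Proof of Proposition 4.1.** Write $\pi_{ay}=\mathbb P(y\in J_a)$, and call $y$ a *marked neighbor* of $a$ if $\pi_{ay}\ge\tau$. Give each vertex initial weight $W(v)=q$ and process the vertices in order. On reaching $a$, put $w=W(a)$ if $W(a)\le1/(1+\lambda)$, and $w=0$ otherwise. Then do exactly one of the following.

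1. With probability $w$, put $a$ in $Z$ and set the weights of its marked neighbors to zero.
2. With probability $\lambda w$, draw $J_a$ afresh and multiply the weight of each marked neighbor $y$ by $(1+\lambda)\mathbf 1\{y\in J_a\}/(\lambda\pi_{ay})$.
3. With the remaining probability, do nothing.

Property (i) is immediate. The multiplier $\xi$ applied to a marked neighbor has conditional mean $(1+\lambda)w+1-(1+\lambda)w=1$. Thus each weight is a martingale. Each weight is also either zero or at least $q$.

For a clique $K$, consider

$$M_K=\prod_{v\in K\text{ processed}}\mathbf 1\{v\in Z\}\prod_{v\in K\text{ unprocessed}}W(v).$$

We claim that $M_K$ is a supermartingale.

- If $a\notin K$ has at most one marked neighbor in $K$, the conditional mean is unchanged.
- If $a\notin K$ has at least two marked neighbors in $K$, they are adjacent and cannot both belong to $J_a$. So $M_K$ vanishes in cases 1 and 2 and is unchanged in case 3.
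- If $a\in K$, then $M_K$ vanishes unless case 1 occurs. That case has probability $w\le W(a)$, replaces the factor $W(a)$ by 1, and increases no other factor.

This proves the claim, and hence (ii). Applied to an edge $ay$ just before $a$ is processed, the claim also gives $\mathbb E[W(a)W(y)]\le q^2$.

Let $y$ be a marked neighbor of $a$, and use the convention $0\log0=0$. At step $a$, the conditional expected increase of $W(y)\log(W(y)/q)$ is

$$W(y)\,\mathbb E[\xi\log\xi\mid\text{past}]=W(y)(1+\lambda)w\log\frac{1+\lambda}{\lambda\pi_{ay}}\le\kappa W(a)W(y).$$

The final weight $W^*$ of $y$ therefore satisfies $\mathbb E[W^*\log(W^*/q)]\le\kappa q^2d_y$. The integrand is nonnegative, and it is at least $\Lambda W^*$ when $W^*>1/(1+\lambda)$. Since $\mathbb EW^*=q$,

$$\mathbb P(y\in Z)=\mathbb E\big[W^*\mathbf 1\{W^*\le1/(1+\lambda)\}\big]\ge q-\kappa q^2d_y/\Lambda.\qquad∎$$

**Proof of Lemma 4.2.** We use induction on $n=|V(F)|$. If $F$ is a single block, no refinement is needed. Otherwise write $F=F_1\cup F_2$, where $F_1,F_2$ are smaller connected graphs, each a union of blocks of $F$, with exactly one common vertex $v$. A copy of $F_i$ is *rooted at $x$* if $x$ plays the role of $v$. Let $j$ be the order of $\mathcal C$. All sets $R(\cdot)$ below refer to $\mathcal C$.

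For each $x\in V$, choose copies $A_1(x),A_2(x),\dots$ of $F_1$ rooted at $x$, for as long as possible, subject to the requirement that

$$R_l(x)=R(A_l(x))\setminus\bigcup_{i<l}R(A_i(x))$$

has more than $\sqrt\varepsilon\,d^j$ elements. These are disjoint subsets of $R(\{x\})$, so at most $\varepsilon^{-1/2}$ copies are chosen.

Consider a cell $X$ of a tuple $\sigma$ and a vertex $x\in X$. If $\sigma\in R_l(x)$ for some $l$, give $x$ type 2 and draw arcs from $x$ to the other vertices of $A_l(x)$. Those vertices lie in $X$. Otherwise give $x$ type 1.

The resulting digraph on $X$ has out-degrees less than $n$. Its underlying graph is thus $(2n-2)$-degenerate and has a proper coloring with $2n$ colors. Partition $X$ by type and color. Do this for all cells, and let $\mathcal C^i$ be the system formed by the pieces of type $i$. We claim that

$$\delta_{\mathcal C^i}[F_i]\le\sqrt\varepsilon\qquad(i=1,2).\tag{A.3}$$

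Let $A$ be a copy of $F_1$ rooted at $x$. If $A$ lies in a type 1 piece for $\sigma$, then $\sigma\in R(A)\setminus\bigcup_lR_l(x)$. There are at most $\sqrt\varepsilon\,d^j$ such tuples, because the selection at $x$ has stopped.

Now let $A$ be a copy of $F_2$ rooted at $x$. If $A$ lies in a type 2 piece for $\sigma$, then $\sigma\in R_l(x)$ for some $l$. All vertices of $A$ have the color of $x$, while the other vertices of $A_l(x)$ do not. Hence $A\cup A_l(x)$ is a copy of $F$, and it lies in one original cell of $\sigma$. For each $l$ this allows at most $\varepsilon d^j$ tuples. Summing over $l$ proves (A.3).

Apply the induction hypothesis to $\mathcal C^1,F_1$ and to $\mathcal C^2,F_2$. Together, the two refinements form a refinement $\mathcal C'$ of $\mathcal C$ with boundedly many pieces per cell. The density $\delta_{\mathcal C'}[B]$ is at most the sum of the two resulting densities, which gives the required bound. ∎

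**Proof of Lemma 4.3.** We use the double counting of Kővári, Sós and Turán (1954). Let $U$ be the vertex set of a copy of $F$, and let $A$ be its set of common earlier neighbors, so $|A|\le d$. For $\sigma\in R(U)$, let $n_\sigma$ count the vertices of $A$ in the cell of $\sigma$ containing $U$. Then

$$\delta_{\mathcal C^+}(U)=d^{-j-1}\sum_{\sigma\in R(U)} n_\sigma.$$

Any $t$ distinct vertices of $A$, together with $U$, carry a copy of $E_t\vee F$. Counting ordered choices of these vertices gives

$$\sum_{\sigma\in R(U)}\max\{n_\sigma-t,0\}^t\le d^t\,\varepsilon d^j.$$

The sum has at most $d^j$ terms. Jensen's inequality now gives $d^{-j}\sum_\sigma n_\sigma\le\varepsilon^{1/t}d+t$. ∎

**Proof of Proposition 4.4.** We first define connected graphs $F_0,\dots,F_h$ with $h(F_j)\le h-j$. Obtain $F_0$ from $H$ by joining its components with bridges. This does not change the depth.

Given $F_j$ with $j<h$, choose in each 2-connected block $B$ an independent set $I_B$ with $h(B-I_B)\le h-j-1$. Take the disjoint union of the graphs $B-I_B$ and one edge, and join its components with bridges to obtain $F_{j+1}$. With $t_j=|V(F_j)|$, the graph $B_j=E_{t_j}\vee F_{j+1}$ contains every block of $F_j$. Since $F_h$ is a tree, $B_h=K_2$ contains every block of $F_h$.

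Call a density *small* if, for large $d$, it is at most $d^{-\gamma}$ with $\gamma>0$ depending only on $H$. Both lemmas preserve smallness.

Start with the system of order $0$ whose only cell is $V$. The density of $F_0$ in it is zero, since $G$ is $H$-free. Given a system of order $j$ in which $F_j$ has small density, Lemma 4.2 gives a bounded refinement $\mathcal C_j$ in which $B_j$ has small density. If $j<h$, Lemma 4.3 shows that $F_{j+1}$ has small density in $\mathcal C_j^+$. Continuing to $j=h$ proves (i)–(iii).

If $H$ is flat, let $F_h$ instead be a tree with at least two vertices containing the forest in Definition 1. Put $F_j=E_{|V(H)|}\vee F_{j+1}$ for $j<h$. Then $H\subseteq F_0$. We apply Lemma 4.3 $h$ times and need Lemma 4.2 only at order $h$. ∎

**Proof of Theorem 4.5.** Fix the systems of Proposition 4.4 and write $\delta_j=\delta_{\mathcal C_j}$. Put

$$D_h=d^{\gamma/4},\qquad D_j=\frac{\log D_{j+1}}{(\log\log D_{j+1})^2}\quad(1\le j<h),\qquad p_j=D_j/d.$$

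Each $D_j$ tends to infinity. Moreover,

$$\log D_1=\tfrac\gamma4\log d\ \text{ if }h=1,\qquad \log D_1\sim L_h(d)\ \text{ if }h\ge2.\tag{A.4}$$

We construct random sets $S_h\supseteq\dots\supseteq S_1$ such that:

(a) $\mathbb P(y\in S_j)\ge(1-o(1))p_j$ for every vertex $y$;

(b) $\mathbb P(K\subseteq S_j)\le p_j^{|K|}$ for every clique $K$;

(c) every edge $e$ inside $S_j$ has $\delta_j(e)\le D_j^{-4}$.

For $S_h$, select vertices independently with probability $p_h$. Suppose now that $S=S_{j+1}$ has been constructed, where $0\le j<h$. Write $p=p_{j+1}$ and $D=D_{j+1}$. Put $\theta=D_j^{-4}$ if $j\ge1$, and $\theta=1$ if $j=0$.

*Step 1: removing exceptional vertices.* For a triangle $a<z<y$ of $G$, define the deterministic number

$$g(a,z,y)=d^{-j}\,\big|\{\sigma\in V^j: z,y\text{ lie in one cell of }(\sigma,a)\text{ in }\mathcal C_{j+1}\}\big|.$$

For each edge $z<y$ we have $\sum_ag(a,z,y)=d\,\delta_{j+1}(zy)$. Let $\ell(y)$ be the sum of $g(a,z,y)$ over the triangles $a<z<y$ contained in $S$. By (c), only edges $zy$ with $\delta_{j+1}(zy)\le D^{-4}$ contribute. By (b),

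$$\mathbb E\,\ell(y)\le p^3d^2D^{-4}=pD^{-2}.$$

Put $S^*=\{y\in S:\ell(y)\le\theta/2\}$. Markov's inequality gives $\mathbb P(y\in S\setminus S^*)\le2pD^{-2}/\theta=o(p)$.

*Step 2: the random sets.* Condition on $S$. For $a\in S^*$, the tuples ending in $a$ have at most $Cd^j$ cells in $\mathcal C_{j+1}$ in total. Select one of these cells at random, each with probability $1/(Cd^j)$, and select the empty set with the remaining probability. Intersect the selected set with $S^*$. Let $J_a$ consist of the vertices of this intersection that have no earlier neighbor in it. Then $J_a$ is an independent subset of $N^+(a)\cap S^*$.

Let $a<y$ be an edge inside $S^*$. The vertex $y$ lies in a cell of $(\sigma,a)$ exactly when $a$ and $y$ share a cell of $\sigma$. So $y$ belongs to the selected set with probability $\delta_j(ay)/C$. An earlier neighbor $z\in S^*$ of $y$ can belong to that set only if $a<z<y$ is a triangle. In that case both $y$ and $z$ belong to it with probability $g(a,z,y)/C$. Consequently,

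$$\mathbb P(y\in J_a)\ge\frac{\delta_j(ay)-\ell(y)}C.\tag{A.5}$$

Apply Proposition 4.1 to $G[S^*]$, with deterministic parameters $\tau,\lambda,q$ specified below, and call the output $S_j$. By (b), $\mathbb E[d_y\mathbf 1\{y\in S^*\}]\le p^2d=pD$. Averaging over $S$ gives, for every clique $K$ and vertex $y$,

$$\mathbb P(K\subseteq S_j)\le(pq)^{|K|},\qquad \mathbb P(y\in S_j)\ge pq\Big(1-o(1)-\frac{\kappa qD}{\Lambda}\Big).\tag{A.6}$$

*Step 3: the rounds with $j\ge1$.* Take $\tau=\theta/(2C)$, $\lambda=1$ and $q=D_j/D$. By (A.5), every edge $a<y$ inside $S^*$ with $\delta_j(ay)>\theta$ has $y\in Q_\tau(J_a)$. Thus $S_j$ satisfies (c).

Here $\kappa=O(\log\log D)$ and $\Lambda\sim\log D$, so $\kappa qD/\Lambda=O(1/\log\log D)$. Since $pq=p_j$, properties (a) and (b) follow from (A.6).

*Step 4: the round with $j=0$.* Now $\ell(y)$ is an integer, so it vanishes on $S^*$. Take $\tau=1/C$, fix any $\lambda\ge1$, and put $q=\log D/(2\kappa D)$. By (A.5), $S_0$ contains no edge whose ends share a cell of $\mathcal C_0$. Since $\kappa qD/\Lambda\to1/2$, (A.6) gives

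$$\mathbb P(y\in S_0)\ge(1-o(1))\frac{\log D_1}{4\kappa d}.$$

Intersecting $S_0$ with a uniformly chosen cell of $\mathcal C_0$ gives an independent set and loses at most a factor $C$ in coverage. Together with (A.4), this proves the first claim.

Finally, suppose that $H$ is flat and $h\ge2$. Then $\mathcal C_0$ has the single cell $V$, and every tuple has at most one cell in $\mathcal C_1$. In the last round we may therefore replace $C$ by 1. The set $S_0$ is itself independent, and $\kappa=(1+\lambda)\log(1+1/\lambda)$. Thus $\chi_f(G)\le(4\kappa+o(1))d/L_h(d)$ for every fixed $\lambda$. Since $\kappa\to1$ as $\lambda\to\infty$, the second claim follows. ∎

### A.3 Proof in Section 6

**Proof of Theorem 6.2.** Let $B$ consist of a path $b,u,v,b'$ and two nonadjacent vertices $a,a'$, each joined to the whole path. It is 2-connected and has depth one.

Suppose that $I$ is independent and $B-I$ is a forest. The neighborhood of $u$ contains the cycle $a,b,a',v$, so $u\notin I$. Similarly $v\notin I$. The triangle $auv$ then forces $a\in I$.

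Form $H_T$ from $T$ copies of $B$ by identifying the vertex $u$ of each copy but the last with the vertex $a$ of the next. Its blocks are the copies of $B$, so its depth is one.

Fix $\eta\in(0,1)$. By Theorem 3.2 there is a $\lfloor(1-\eta)d\rfloor$-degenerate graph $\Gamma$ with no cycle of length at most 6 and with

$$\alpha=\frac1{\chi_f(\Gamma)}\le(1+o(1))\frac{\log d}{(1-\eta)d}.$$

Apply Proposition 3.1 with $k=\lfloor\eta d\rfloor$, $g=6$ and $T$ layers. The resulting graph $G'$ is $d$-degenerate. By (ii) and the property of $B$ just proved, every copy of $B$ in $G'$ has $a$ in a lower layer than $u$. A copy of $H_T$ would need $T+1$ layers, so $G'$ is $H_T$-free. By (i),

$$\frac1{\chi_f(G')}\le O\Big(\frac{\log\log d}{d}\Big)+\frac\alpha T\le(1+o(1))\frac{\log d}{(1-\eta)Td}.$$

Letting $\eta\to0$ completes the proof. ∎
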